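\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ktop}{K^{\mathrm{top}}_{\ast}}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title{The Baum-Connes conjecture without coefficients and product groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Baum-Connes conjecture with coefficients passes to direct products of groups. In this paper, we show that the original conjecture does not. We construct a finitely generated group $H$ whose assembly map is an isomorphism, while the reduced $C^{\ast}$-algebra of $H\times H$ contains a projection with irrational trace. As applications, the algebra $C^{\ast}_r(H)$ fails the K\"unneth formula, and the equivariant coarse Baum-Connes conjecture is not closed under products.
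\end{abstract}
\pagestyle{plain}
\maketitle

\section{Introduction}

The Baum-Connes conjecture (cf. \cite{BCH}) proposes a topological formula for the $K$-theory of the reduced $C^{\ast}$-algebra of a countable group $G$. It asserts that the assembly map
$$\mu_G:\Ktop(G)\rightarrow K_{\ast}(C^{\ast}_r(G))$$
is an isomorphism. Injectivity implies the Novikov conjecture for $G$, and surjectivity restricts the traces of projections in $C^{\ast}_r(G)$.

The conjecture holds for a-T-menable groups \cite{HK} and for hyperbolic groups \cite{Lafforgue}, even with coefficients. On the other hand, Higson, Lafforgue and Skandalis \cite{HLS} used groups containing expanders (cf. \cite{Gromov}, \cite{Osajda}) to disprove the version with coefficients. Counterexamples to the original version were announced recently in \cite{OAI1} and \cite{OAI2}. It is therefore important to know which constructions preserve the conjecture.

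The most basic construction is the direct product. Oyono-Oyono proved in \cite[Corollary 7.12]{Oyono} that products preserve the conjecture with coefficients. Chabert, Echterhoff and Oyono-Oyono \cite{CEO} obtained the conclusion without coefficients when the reduced $C^{\ast}$-algebra of one factor satisfies the K\"unneth formula. In coarse geometry, Zhang \cite{Zhang} introduced filtered coefficients in order to prove an analogue of Oyono-Oyono's theorem, and noted that the case without coefficients is unknown. All these results assume more about the factors than the conjecture itself. Our main result shows that, for groups, some additional assumption is necessary.

\begin{theorem}\label{main}
There is a finitely generated group $H$ with the following two properties:
\begin{enumerate}
\item the assembly map $\mu_H$ is an isomorphism;
\item $C^{\ast}_r(H\times H)$ contains a projection whose canonical trace is irrational.
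\end{enumerate}
In particular, $\mu_{H\times H}$ is not surjective, even rationally, and the Baum-Connes conjecture is not closed under direct products.
\end{theorem}

The following consequences are proved in Section \ref{Sec-App}.

\begin{corollary}\label{cor-intro}
The algebra $C^{\ast}_r(H)$ does not satisfy the K\"unneth formula. The equivariant coarse Baum-Connes conjecture is not closed under products of metric spaces with bounded geometry.
\end{corollary}

Let us describe the construction. The group $H$ is an extension of a small cancellation group, whose Cayley graph contains expanders, by an abelian group of lamps. Characters of the lamp group are patterns on the Cayley graph. Near each expander, we require patterns to lie in a small linear code. One codeword marks the edges of the expander, which would normally produce a Kazhdan projection as in \cite{HLS}. To prevent this, the extension twists the expander by random signs, depending linearly on the codeword. No spectrum can then be attributed to the large expanders, and $H$ inherits the conjecture from a sequence of simpler groups. In $H\times H$, two equal systems of signs cancel, and the Kazhdan projection appears.

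Several ideas come from earlier work. Irrational traces are the obstruction announced in \cite{OAI1}, although we use no result of that paper. Computing traces from lamplighter patterns is familiar from work on $\ell^2$-Betti numbers, such as \cite{Austin}. The conjecture for lacunary limits is studied in \cite{AF}. Random signs were used to control spectra in \cite{BL} and \cite{MOP}. Pairing a representation with its conjugate is a classical source of non-exactness (cf. \cite{Skandalis}, \cite{Wassermann}).

We do not settle the non-equivariant coarse question of \cite{Zhang}; see Remark \ref{rem-open}.

The paper is organized as follows. Section \ref{Sec-Pre} collects facts on assembly maps and small cancellation. In Section \ref{Sec-Pat}, we define the approximating groups. In Section \ref{Sec-Norm}, we show that a further expander can be added almost without increasing reduced norms. Theorem \ref{main} is proved in Section \ref{Sec-Prod}, and Section \ref{Sec-App} contains the applications.

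\section{Preliminaries}\label{Sec-Pre}

For a matrix $f$ over $\C G$, let $\|f\|_G$ be its norm in the regular representation. We write $\tau$ for the canonical trace, and $N_R(Y)$ for the closed $R$-neighborhood of a set $Y$ of vertices in a graph.

\subsection{The assembly map}
The map $\mu_G$ factors through $\mu_G^{\max}:\Ktop(G)\rightarrow K_{\ast}(C^{\ast}_{\max}(G))$, which is natural for all group homomorphisms (cf. \cite{MV}). We use two known theorems.

\begin{lemma}\label{known}
\begin{enumerate}
\item If a countable group $G$ has an abelian normal subgroup with hyperbolic quotient, then $\mu_G$ is an isomorphism.
\item For every countable group $G$, the trace $\tau$ is rational on $\mu_G(K_0^{\mathrm{top}}(G))$.
\end{enumerate}
\end{lemma}

For (1), the quotient satisfies the conjecture with coefficients by \cite{Lafforgue}, the preimages of its finite subgroups do so by \cite{HK}, and the extension theorem of \cite{Oyono} applies. Statement (2) is due to L\"uck \cite{Luck}.

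\begin{lemma}\label{lift}
Let $G_n\rightarrow G$ be surjections of finitely generated groups which match the generators and are injective on balls of radius tending to infinity. Then every element of $\Ktop(G)$ comes from some $\Ktop(G_n)$.
\end{lemma}
\begin{proof}
The element comes from the equivariant $K$-homology of a Rips complex $P_d(G)$. For large $n$, the kernel of $G_n\rightarrow G$ acts freely on $P_d(G_n)$ with quotient $P_d(G)$. Hence $K_{\ast}^{G_n}(P_d(G_n))\cong K_{\ast}^{G}(P_d(G))$.
\end{proof}

\subsection{Expanders and their labels}
For a finite graph $Z$, let $|Z|$ be its number of vertices and $g(Z)$ its girth.

\begin{lemma}\label{graphs}
There are $c_0>0$ and a sequence $\mathcal Z$ of finite graphs with $|Z|\rightarrow\infty$ such that:
\begin{enumerate}
\item each $Z$ is obtained by deleting a matching from a $100$-regular graph whose non-trivial eigenvalues lie in $[-20,20]$;
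\item $g(Z)\geq c_0\log|Z|$;
\item for every $\eta>0$ and all large $Z$, each subgraph with at most $|Z|^{1/2}$ vertices carries a random forest which contains any given edge of it with probability at least $1-\eta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a random $100$-regular graph on $N$ vertices. With probability tending to one, it satisfies the eigenvalue bound \cite{Friedman}, and its cycles of length at most $c_0\log N$ are pairwise disjoint \cite[Lemma 2.1]{LS}. Delete one edge from each of these cycles.

In the configuration model, the expected number of $v$-element sets spanning more than $(1+\eta)v$ edges is at most $(C(v/N)^{\eta})^v$. The sum over $v\leq N^{1/2}$ tends to zero, so we may assume that there are no such sets, with $\eta\rightarrow0$ along the sequence. A subgraph containing a cycle has at least $g(Z)$ vertices. Hence every subgraph with $v\leq N^{1/2}$ vertices has at most $(1+2\eta)(v-1)$ edges. Now (3) follows from Edmonds' description of the forest polytope \cite{Edmonds}.
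\end{proof}

By (1), the Laplacian of $Z$ has a simple eigenvalue $0$, and its other eigenvalues are at least $78$. In particular, $\diam Z=O(g(Z))$.

Put $\lambda=10^{-4}$, and pass to a subsequence with rapidly increasing girths, all at least $10^6$. By Osajda's theorem \cite{Osajda}, the oriented edges of these graphs can be labelled by a finite symmetric alphabet $S_0$ so that:
\begin{itemize}
\item opposite edges have inverse labels, and the edges leaving a vertex have distinct labels;
\item the label of a reduced path in $Z$ of length at least $\lambda g(Z)$ occurs on no other path in any member of $\mathcal Z$.
\end{itemize}
Let $K=4\cdot100^4$ and $S=S_0\times\{1,\dots,K\}$, with $(s,k)^{-1}=(s^{-1},k)$. A \textit{coloring} of $Z$ assigns a number in $\{1,\dots,K\}$ to each unoriented edge. It refines the labelling to one by $S$, which still has the two properties above. Let $F$ be the free group whose set of letters is $S$.

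\subsection{Small cancellation geometry}
Let $Z_1,\dots,Z_m$ be distinct colored members of $\mathcal Z$. Let $\Gamma$ be the quotient of $F$ by the labels of their closed paths, and let $X$ be its Cayley graph. A \textit{copy of type $j$} is the image of a label-preserving map $Z_j\rightarrow X$. We use the following standard facts (cf. \cite{Ollivier}, \cite[Lemma 2.13]{Gruber}, \cite[Lemma 2.15]{GS}).
\begin{itemize}
\item Copies are isometrically embedded and convex. Thus distinct copies $B,B'$ meet in a set of diameter less than $\lambda\min\{g(B),g(B')\}$, and $\Gamma$ acts freely on the set of copies.
\item Every closed path bounds a van Kampen diagram in which each face $\Pi$ is a simple cycle in a copy, and each interior arc of $\Pi$ is shorter than $\lambda|\Pi|$.
\item Dehn's algorithm applies, so $\Gamma$ is hyperbolic. Moreover, if $X'$ is obtained by adding graphs of girth at least $g$, then closed paths in $X'$ shorter than $g/2$ lift to closed paths in $X$.
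\end{itemize}

The next lemmas are of a well-known kind (cf. \cite{Strebel}, \cite{ACGH}). We include proofs in order to fix the constants.

\begin{lemma}\label{polygon}
Consider such a diagram for a simple closed path with at most four geodesic sides. Each face $\Pi$ has at least $(1-12\lambda)|\Pi|$ exterior edges, and at most $|\Pi|/2$ of them lie on any one side. At most six faces have exterior edges on three or more sides.
\end{lemma}
\begin{proof}
The exterior edges of $\Pi$ on one side lie between two vertices at distance at most $|\Pi|/2$. This proves the bound for one side. For the other claims, we may assume that there are at least two faces.

Suppress the vertices of degree two. Let $e(\Pi)$ and $i(\Pi)$ count the exterior and interior arcs of $\Pi$. Then $i\geq e$, and Euler's formula gives
$$\sum_{\Pi}\big(6-2e(\Pi)-i(\Pi)\big)\geq6.$$
A term with $e\geq2$ is at most $6-3e\leq 0$. If $e=0$, or if $e=1$ and the exterior arc lies in one side, then $i>1/(2\lambda)$ and the term is negative. So a positive term requires a corner inside an exterior arc. There are at most four such faces, each contributing at most $3$. Hence the negative terms add up to at least $-6$.

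It follows that always $i\leq12$, and that at most two faces have $e\geq3$. A face with exterior edges on three sides has $e\geq3$ or has a corner inside an exterior arc.
\end{proof}

\begin{lemma}\label{triangle}
Let $\alpha,\alpha',\beta$ be the sides of a geodesic triangle. An edge lying on exactly one side belongs to a copy $B$ which meets a second side, and which contains at least $\frac25g(B)-|\beta|$ edges of each of $\alpha$ and $\alpha'$.
\end{lemma}
\begin{proof}
The edge lies on a simple closed path made of at most one subsegment of each side. Apply Lemma \ref{polygon} to the face containing it.
\end{proof}

For a copy $B$, put $\theta(B)=g(B)/1000$. Choose a nearest vertex $\pi_B(x)\in B$ for each vertex $x$, and write $d_B(x,y)=d(\pi_B(x),\pi_B(y))$.

\begin{lemma}\label{proj}
Let $B$ be a copy and $\theta=\theta(B)$.
\begin{enumerate}
\item If a geodesic from $x$ to $y$ misses $B$, then $d_B(x,y)\leq\theta$. Otherwise, it meets $B$ in a segment whose ends are within $\theta$ of $\pi_B(x)$ and $\pi_B(y)$, respectively. In particular, $d_B(x,y)\leq d(x,y)+2\theta$.
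\item If $B'\neq B$ is a copy and $x,y\in B'$, then $d_B(x,y)\leq3\theta$. If also $d(o,B')\leq d(o,B)$ for a vertex $o$, then $d_B(o,x)\leq5\theta$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), it suffices to show that $d(b,b')\leq\theta$ whenever $b,b'\in B$ are joined by a path made of at most three geodesics and having no other vertices in $B$. We may assume that the path is simple and that $d(b,b')>1$. Close it up by a geodesic $\beta\subseteq B$, and let $\Pi$ be a face with an exterior edge on $\beta$.

By Lemma \ref{polygon}, $\Pi$ has an edge on another side, so it belongs to a copy different from $B$. Hence it has fewer than $\lambda\min\{|\Pi|,g(B)\}$ edges on $\beta$, and it must have exterior edges on two further sides. There are at most six such faces, so $|\beta|\leq6\lambda g(B)\leq\theta$.

For (2), a geodesic between $x$ and $y$ lies in $B'$, so it has at most $\theta$ edges in $B$. A shortest path from $o$ to $B'$ meets $B$ at most in its last vertex. Now apply (1).
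\end{proof}

\begin{lemma}\label{structure}
\begin{enumerate}
\item The mod $2$ cycle space of $X$ is the direct sum of the cycle spaces of the copies.
\item There are a spanning tree of $X$ and pairwise disjoint vertex sets $D_B\subseteq B$, such that every edge outside the tree is an edge of some copy $B$ with both ends in $D_B$.
\item Let $Z$ be a further colored member of $\mathcal Z$. The label of any reduced path in $Z$ is the unique geodesic word for the element of $\Gamma$ which it represents.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a vertex $o$.

(1) The cycles of the copies span by the definition of $\Gamma$. In a finite sum of non-zero cycles from distinct copies, consider a copy $B$ farthest from $o$. Its cycle contains a vertex at distance more than $g(B)/3$ from $\pi_B(o)$. By Lemma \ref{proj}(2), this vertex lies in no other copy of the sum. So the sum is non-zero.

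(2) Take a spanning tree whose paths $\gamma_x$ from $o$ to $x$ are geodesics. Let $x\in D_B$ if $B$ contains a terminal segment of $\gamma_x$ of length at least $g(B)/3$. These sets are disjoint because copies have small intersections. For an edge $\{x,y\}$ outside the tree, apply Lemma \ref{triangle} to $\gamma_x$, $\gamma_y$ and this edge, and use convexity.

(3) Trace a shortest counterexample in $X$. It consists of a unique geodesic $\alpha$ followed by an edge, and a different path $\alpha'$ with the same ends is geodesic. The last edge lies on neither $\alpha$ nor $\alpha'$. By Lemma \ref{triangle}, some copy $B$ contains a segment of $\alpha$ longer than $g(B)/3$. Its label also occurs in $Z$, which is impossible.
\end{proof}

\section{Groups defined by admissible patterns}\label{Sec-Pat}

In this section, we impose linear constraints on lamp configurations, show that these constraints can be satisfied, and define the groups $H_n$.

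\subsection{Systems of codes}
A \textit{pattern} on a group $\Gamma$ is a function $\omega:\Gamma\rightarrow\F_2^S$, and $(\gamma\omega)(x)=\omega(\gamma^{-1}x)$. We regard $\omega(x)$ as a subset of $S$. A vertex $x$ is \textit{good} if $\omega(x)$ has $99$ or $100$ elements. The \textit{marker} of a colored graph assigns to each vertex the set of labels of the edges leaving it.

Suppose that we are given, for $1\leq j\leq n$, a colored graph $Z_j\in\mathcal Z$, an integer $R_j\geq1$, and a finite-dimensional space $\widehat C_j$ of patterns on $\Gamma_j$. Here $\Gamma_j$ is the group defined by $Z_1,\dots,Z_j$, with Cayley graph $X_j$, and $\Gamma_0=F$. Identify $Z_j$ with a copy through the identity $e\in X_j$. Put $\delta_0=0$ and
\begin{gather*}
U_j=N_{R_j}(Z_j),\qquad \widehat R_j=R_j+2\delta_{j-1},\qquad \widehat U_j=N_{\widehat R_j}(Z_j),\\
\delta_j=\delta_{j-1}+\diam\widehat U_j,\qquad C_j=\widehat C_j|_{U_j}.
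\end{gather*}
Condition (S1) below ensures that $\widehat U_j$ maps isometrically into every later $X_m$.

For a copy $B=\gamma Z_j$ in $X_m$, write $U(B)=\gamma U_j$ and $\widehat U(B)=\gamma\widehat U_j$. A pattern $\omega$ is \textit{admissible at $B$} if $(\gamma^{-1}\omega)|_{U_j}\in C_j$. We then call this restriction the \textit{codeword} of $\omega$ at $B$. A pattern is \textit{$j$-admissible} if it is admissible at all copies of type at most $j$.

\begin{definition}\label{system}
These data, together with linear maps $\kappa_j:C_j\rightarrow\F_2^{E(Z_j)}$, form a \textit{system of length $n$} if the following hold for each $j$.
\begin{enumerate}
\item[(S1)] $\theta(Z_j)\geq R_j+3\delta_{j-1}$.
\item[(S2)] The elements of $\widehat C_j$ are $(j-1)$-admissible. For each $p\in Z_j$, every $(j-1)$-admissible pattern on $\Gamma_j$ agrees with some element of $\widehat C_j$ on $\widehat U_j\cap N_{g(Z_j)/10}(p)$.
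\item[(S3)] Some $m_j\in C_j$ restricts to the marker of $Z_j$. Every other element of $C_j$ has at most $|Z_j|/100$ good vertices in $Z_j$.
\item[(S4)] For $0\neq u\in C_j$, the adjacency matrix of $Z_j$ with signs $(-1)^{\kappa_j(u)}$ has norm at most $21$.
\end{enumerate}
\end{definition}

\subsection{Extension of patterns}
Fix a system of length $n$. In the next lemma, $X=X_m$ with $j\leq m\leq n+1$ and $j\leq n$. When $m=n+1$, we only assume that $Z_{n+1}$ is a colored graph with $\theta(Z_{n+1})\geq3\delta_n$. A set $\Sigma$ is \textit{star-shaped about $o$} if it contains a geodesic from $o$ to each of its vertices.

\begin{lemma}\label{extend}
Let $o$ be a vertex of $X$.
\begin{enumerate}
\item[(a)] Let $j\geq1$, let $\omega$ be $(j-1)$-admissible, and let $\mathcal B$ be a set of copies of type $j$. Suppose that $\omega$ is admissible at the other copies $B'$ of type $j$. Let $Y$ contain $U(B')$ for all these $B'$, and suppose that $d_B(o,x)\leq20\theta(B)$ for all $x\in Y$ and $B\in\mathcal B$. Then some $j$-admissible pattern agrees with $\omega$ on $Y$.
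\item[(b)] Let $\Sigma$ be star-shaped about $o$, and let $R\geq0$. Suppose that $\omega$ is admissible at every copy of type at most $j$ within distance $R+\delta_j$ of $\Sigma$. Then some $j$-admissible pattern agrees with $\omega$ on $N_R(\Sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Statement (b) is trivial for $j=0$. We assume it for $j-1$ and prove both statements for $j$. Write $\theta=\theta(Z_j)$.

Firstly, we repair $\omega$ at one copy $B\in\mathcal B$ without changing it on
$$Y_B=\{x:d_B(o,x)\leq20\theta\}.$$
Let $p=\pi_B(o)$. Apply (S2) to the pull-back to $X_j$ of a translate of $\omega$. It gives a translate $c$ of an element of $\widehat C_j$ which agrees with $\omega$ on $\widehat U(B)\cap N_{100\theta}(p)$. Let $\eta$ equal $c-\omega$ on $\widehat U(B)$ and zero elsewhere. Let $\Sigma'$ be the union of $B$ and of geodesics $[p,x]$, one for each $x\in Y_B$. It is star-shaped about $p$.

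We claim that $\eta$ vanishes on the $\widehat R_j$-neighborhood of each $[p,x]$. By Lemma \ref{proj}(1), the last vertex $q$ of $[p,x]$ in $B$ satisfies $d(p,q)\leq21\theta$. If $y$ comes after $q$ on this geodesic, the same lemma gives $d(q,y)\leq\theta+d(y,B)$. Hence every vertex of $\widehat U(B)$ within $\widehat R_j$ of $[p,x]$ is within $22\theta+3\widehat R_j\leq25\theta$ of $p$. This proves the claim.

Now let $B'$ be a copy of type less than $j$ within distance $R_j+\delta_{j-1}$ of $\Sigma'$. Then $U(B')$ lies in $\widehat U(B)$ or in one of the neighborhoods just considered. In both cases $\eta$ is admissible at $B'$. By (b) for $j-1$, there is a $(j-1)$-admissible $\eta'$ which agrees with $\eta$ on $N_{R_j}(\Sigma')$. The pattern $\omega+\eta'$ is $(j-1)$-admissible, is admissible at $B$, and equals $\omega$ on $Y_B$.

Secondly, we repair the copies in $\mathcal B$ one at a time, in order of non-decreasing distance from $o$. If $B'$ precedes $B$, then Lemma \ref{proj} gives
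$$d_B(o,x)\leq5\theta+R_j+2\theta\leq8\theta\qquad\text{for }x\in U(B').$$
So each repair preserves the earlier ones, as well as the pattern on $Y$. A limit point of the resulting patterns proves (a).

Finally, we prove (b). Applying (b) for $j-1$ with radius $R+\diam\widehat U_j$, we may assume that $\omega$ is $(j-1)$-admissible, and admissible at the copies $B'$ of type $j$ within distance $R$ of $\Sigma$. Let $\mathcal B$ consist of the other copies of type $j$. Let $Y$ be the union of $N_R(\Sigma)$ and these sets $U(B')$.

Each $x\in N_R(\Sigma)$ is joined to $o$ by two geodesics which miss every $B\in\mathcal B$. Thus $d_B(o,x)\leq2\theta$. By Lemma \ref{proj}, we get $d_B(o,x)\leq8\theta$ on all of $Y$. So (a) applies.
\end{proof}

Let $P_n$ be the compact group of $n$-admissible patterns on $\Gamma_n$. Pulling back embeds $P_{n+1}$ in $P_n$.

\begin{corollary}\label{exist}
\begin{enumerate}
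\item If $Z_{n+1}$ is a colored graph with $\theta(Z_{n+1})\geq3\delta_n$, then every function $Z_{n+1}\rightarrow\F_2^S$ extends to an $n$-admissible pattern on $\Gamma_{n+1}$.
\item For a system of length $n+1$ with $\rho+2\delta_n\leq\theta(Z_{n+1})$, every element of $P_n$ agrees on $N_\rho(e)$ with the pull-back of an element of $P_{n+1}$.
\item Restriction $P_n\rightarrow C_j$ is surjective for all $j\leq n$.
\end{enumerate}
\end{corollary}
\begin{proof}
Take $o=e$ throughout.

(1) Apply Lemma \ref{extend}(a) for $j=1,\dots,n$, with $Y=Z_{n+1}$ and $\mathcal B$ the set of all copies of type $j$. The hypothesis holds by Lemma \ref{proj}(2).

(2) Transport the pattern from $N_{\rho+2\delta_n}(e)$ to $X_{n+1}$ and extend it by zero. Apply Lemma \ref{extend}(b) with $\Sigma=\{e\}$ and $j=n$. Then apply (a) to all copies of type $n+1$, with $Y=N_\rho(e)$.

(3) For $j=n$, apply (a) to an element of $\widehat C_n$, with $Y=U_n$ and $\mathcal B$ the set of copies of type $n$ other than $Z_n$. The cases $j<n$ follow by induction from (2), with $\rho=\delta_{n-1}$.
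\end{proof}

\subsection{The groups and their representations}
Let $V_n$ be the $\Gamma_n$-module of continuous homomorphisms $P_n\rightarrow\F_2$. It is generated by the \textit{lamps} $t_s(\omega)=\omega(e)_s$, for $s\in S$. For a mod $2$ cycle $c$ in a copy $\gamma Z_j$, define $\hol(c)\in V_n$ by
$$\hol(c)(\omega)=\big\langle\kappa_j\big((\gamma^{-1}\omega)|_{U_j}\big),\ \gamma^{-1}c\big\rangle.$$
By Lemma \ref{structure}(1), this extends to an equivariant linear map on the cycle space of $X_n$. An element $r\in\ker(F\rightarrow\Gamma_n)$ defines a closed path at $e$, hence an element $\hol(r)$. The pairs $(\hol(r),r)$ form a normal subgroup of $V_n\rtimes F$ which meets $V_n$ trivially. Let $H_n$ be the quotient. We obtain an extension
$$1\rightarrow V_n\rightarrow H_n\rightarrow\Gamma_n\rightarrow1,$$
so $\mu_{H_n}$ is an isomorphism by Lemma \ref{known}.

The maps $\hol$ are compatible with pulling back patterns. Hence there are surjections $H_n\rightarrow H_{n+1}$. All these groups are quotients of one finitely generated free group $E$, generated by the letters and the lamps.

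For $\omega\in P_n$, choose signs $a_\omega$ on the edges of $X_n$ whose product along each cycle $c$ is $(-1)^{\hol(c)(\omega)}$. The formulas
$$(\varrho_\omega(s)\xi)(x)=a_\omega(x,xs)\xi(xs),\qquad(\varrho_\omega(v)\xi)(x)=(-1)^{v(x^{-1}\omega)}\xi(x),$$
for $s\in S$ and $v\in V_n$, define a representation of $H_n$ on $\ell^2(\Gamma_n)$. It is induced from the character $\omega$ of the abelian group $V_n$. Therefore, with respect to Haar measure on $P_n$,
\begin{equation}\label{fibres}
\|f\|_{H_n}=\sup_{\omega\in P_n}\|\varrho_\omega(f)\|,\qquad\tau(h)=\int_{P_n}\langle\varrho_\omega(h)1_e,1_e\rangle\,d\omega.
\end{equation}
Two systems of signs with the same products along cycles differ by conjugation with a diagonal sign matrix. We call this a \textit{change of gauge}.

\section{Norm estimates}\label{Sec-Norm}

In this section, we fix a system of length $n$ and add a large graph $Z=Z_{n+1}$ of girth $g$. Copies of type $n+1$ are called \textit{new}, and the others \textit{old}. The sizes of balls of a given radius in $X_{n+1}$ are bounded independently of $Z$, by comparison with $F$.

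\subsection{Localization near the new copies}

\begin{lemma}\label{local}
Given $r$ and $\varepsilon>0$, there is $R$ such that the following holds for all large colored $Z$. There are functions $\varphi_i:X_{n+1}\rightarrow[0,1]$ with $\sum_i\varphi_i^2=1$ and
$$\sum_i\varphi_i(x)\varphi_i(y)\geq1-\varepsilon\qquad\text{whenever }d(x,y)\leq r,$$
each supported in a ball of radius $R$ or in the $R$-neighborhood of a new copy.
\end{lemma}
\begin{proof}
Let $L>\delta_n$ be an integer, and assume that $\theta=g/1000\geq L$. Choose geodesics $\gamma_x$ from $e$ to each vertex $x$. Let $z(x)$ be the vertex of $\gamma_x$ at distance $\max\{0,L\lfloor d(e,x)/L\rfloor-3L\}$ from $e$.

We assign a tag to each $x$. If some new copy $B$ satisfies $d(x,B)\leq4L$ and $d_B(e,x)\geq g/4$, the tag is such a copy. Otherwise, the tag is $z(x)$. We claim that the vertices $y$ of any ball $N_L(x)$ have at most $M$ different tags, where $M$ does not depend on $L$ or $Z$.

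Suppose that the tag of $y$ is a copy $B$. Then $d_B(e,x)\geq g/5$ and $d(x,B)\leq5L$. By Lemma \ref{proj}(1), $B$ contains the part of $\gamma_x$ at distances between $g/20$ and $g/10$ from $x$. This determines $B$.

Suppose that the tag is $z(y)\neq e$, and that $z(y)\notin\gamma_x$. Let $\beta$ be a geodesic from $x$ to $y$, so that $d(z(y),\beta)\geq2L$. Lemma \ref{triangle} gives a copy $B$ through $z(y)$ which meets $\gamma_x\cup\beta$. If $B$ were new, it would contain at least $g/3$ edges of $\gamma_y$. Then $d_B(e,y)\geq g/4$, and the tag of $y$ would be a copy. So $B$ is old, and $z(y)$ is within $\delta_n$ of $\gamma_x$.

Thus every tag $z(y)\neq e$ is within $2\delta_n$ of the vertex of $\gamma_x$ at the same distance from $e$. This distance takes at most three values, which proves the claim.

Let $A_i$ be the set of vertices with tag $i$. Put $\psi_i(x)=\max\{0,1-d(x,A_i)/L\}$ and $\varphi(x)=\psi(x)/\|\psi(x)\|_2$. Then $\|\varphi(x)-\varphi(y)\|_2\leq2\sqrt{2M}\,d(x,y)/L$. Take $L$ large and $R=5L$.
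\end{proof}

\subsection{Random colors}
Groups act on their Cayley graphs by right multiplication in the next lemma. It will handle the zero codeword.

\begin{lemma}\label{colors}
Fix a self-adjoint matrix $f$ over $\C\Gamma_n$, a radius $R$, and $\varepsilon>0$. Color the edges of $Z$ independently and uniformly. With probability tending to one as $|Z|\rightarrow\infty$, the compression to $N_R(Z)$ of the operator defined by $f$ on $\ell^2(\Gamma_{n+1})$ has norm at most $\|f\|_{\Gamma_n}+\varepsilon$.
\end{lemma}
\begin{proof}
Let $f$ have size $d$ and support in $N_r(e)$. For $z\in Z$, let $\Lambda_z\subseteq\Gamma_n$ be the group of labels of closed paths in $Z$ at $z$. Then $Z$ maps to the right $\Gamma_n$-set $\Omega=\Lambda_e\backslash\Gamma_n$, the stabilizer of $z$ is $\Lambda_z$, and $\Omega$ maps onto $\Gamma_{n+1}$.

The last map is injective on $N_{R+r}(Z)$. Indeed, two points with the same image give a path of bounded length between two vertices of $Z$. By convexity, it closes up inside $Z$ to a closed path of bounded length, which lifts to $X_n$. So our compression $T$ may be computed in $\ell^2(\Omega)$.

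Put $k=g^2$ and $\ell=2kr+2R$. By Jensen's inequality, $\|T\|^{2k}$ is at most the trace of the compression of $f^{2k}$ to $N_R(Z)$. Therefore
$$\|T\|^{2k}\leq\sum_{z\in Z}\ \sum_{h\in N_R(e)}\ \sum_{v\in\Lambda_z}\big|\tr f^{2k}(h^{-1}vh)\big|.$$
Only elements $v$ of length at most $\ell$ contribute. For these, let $\phi(v)$ be the expected number of $z$ with $v\in\Lambda_z$. The Cauchy-Schwarz inequality gives
$$\mathbb E\|T\|^{2k}\leq d\,|N_R(e)|\,\|f\|_{\Gamma_n}^{2k}\,\|\phi\|_2.$$

Take two independent colorings. By Lemma \ref{structure}(3), $\|\phi\|_2^2$ is at most the expected number of pairs $(p,p')$ of reduced closed paths in $Z$, of length at most $\ell$, such that the first label of $p$ equals the second label of $p'$. Let $m(p)$ be the number of distinct edges of $p$. A given pair has probability at most $K^{-\max\{m(p),m(p')\}}$. Hence
$$\|\phi\|_2\leq\sum_pK^{-m(p)/2}.$$

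At most $100^{2m}$ connected subgraphs with $m$ edges contain a given vertex. A reduced path is determined by its length, its last vertex, and its vertices at multiples of $\lfloor g/3\rfloor$. Thus a subgraph with at most $\ell$ edges contains at most $(\ell+1)^{4\ell/g+2}$ reduced paths of length at most $\ell$ starting at a given vertex. Since $K^{1/2}=2\cdot100^2$, we obtain
$$\|\phi\|_2\leq2|Z|(\ell+1)^{4\ell/g+2}=e^{o(k)},$$
where we used $\log|Z|=O(g)$. Markov's inequality completes the proof.
\end{proof}

\subsection{Random signs}
Let $T$ be a block matrix indexed by the vertices of $Z$, with $T(x,y)=0$ for $d(x,y)>r$, where $r<g/2$. For signs $\sigma$ on the edges, let $T_\sigma(x,y)$ be $T(x,y)$ times the product of $\sigma$ along the geodesic from $x$ to $y$.

\begin{lemma}\label{signs}
Given $r,d,M\geq1$ and $\varepsilon>0$, there is $R'$ such that the following holds for all large $Z$. Let $T$ as above be self-adjoint, with blocks of size at most $d$ and norm at most $M$. Suppose that its compressions to balls of radius $R'$ have norm at most $a$. Then, for independent uniform signs,
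$$\mathbb P(\|T_\sigma\|>a+\varepsilon)\leq\exp(-|Z|^{1/3}).$$
\end{lemma}
\begin{proof}
We may assume that $a\leq100^{r+1}M$, since this number always bounds $\|T_\sigma\|$. Put $k=\lceil|Z|^{2/5}\rceil$ and fix $o\in Z$.

Let $\widetilde Z$ be the mod $2$ homology cover. Its vertices are pairs $(x,\alpha)$, where $\alpha$ is a set of edges with mod $2$ boundary $o+x$. Traversing an edge adds it to $\alpha$ modulo $2$. Let $\widetilde T$ be the lift of $T$, and put $\tilde o=(o,\emptyset)$. Averaging over the signs gives
$$\mathbb E\,T_\sigma^{2k}(o,o)=\widetilde T^{2k}(\tilde o,\tilde o).$$
We shall show that the compression $T'$ of $\widetilde T$ to $N_{2kr}(\tilde o)$ has norm at most $a+\varepsilon/2$. Then $\mathbb E\tr T_\sigma^{2k}\leq d|Z|(a+\varepsilon/2)^{2k}$, and Markov's inequality proves the lemma.

Choose $0<\eta<1$ with $100^{r+1}Mr\eta\leq\varepsilon/2$, and put $R'=2\lceil4/\eta\rceil$. We construct a random forest in $W=N_{(2k+1)r}(\tilde o)$, with components of diameter at most $R'$, which contains each edge of $W$ with probability at least $1-\eta$.

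Let $A$ contain each edge of $Z$ independently with probability $\eta/4$. Choose $\ell$ with $(1-\eta/4)^\ell\leq\eta/8$. Call $(x,\alpha)$ \textit{anchored} if $x$ is within distance $\ell$ of $o$ or of an edge of $\alpha\cap A$. Since $\alpha$ contains a path from $x$ to $o$, each vertex is anchored with probability at least $1-\eta/8$. Delete the edges lying over $A$, and the edges with an end that is not anchored.

On each remaining component, $\alpha\cap A$ is constant and has at most $(2k+1)r$ elements. Hence the component projects into a subgraph of $Z$ with $O(k)\leq|Z|^{1/2}$ vertices. By Lemma \ref{graphs}(3), this subgraph carries a random forest which omits each edge with probability at most $\eta/4$. Keep only the edges lying over it. They form a forest, because the projection is locally injective.

Finally, root each tree and delete the edges whose depth lies in a uniformly chosen residue class modulo $\lceil4/\eta\rceil$. The total probability of deleting a given edge is at most $\eta$.

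Retain only those entries of $T'$ whose geodesic lies in the forest. The components project isometrically to $Z$, so the result is a direct sum of compressions of $T$ to subsets of $R'$-balls. It has norm at most $a$. Its expectation differs from $T'$ by at most $Mr\eta$ in each entry, hence by at most $\varepsilon/2$ in norm. Thus $\|T'\|\leq a+\varepsilon/2$.
\end{proof}

\subsection{Adding one graph}

\begin{proposition}\label{step}
Let $\mathcal F$ be a finite set of square matrices over $\C E$, and let $\varepsilon,\rho,c>0$. Every system of length $n$ extends to a system of length $n+1$ such that:
\begin{enumerate}
\item $\|f\|_{H_{n+1}}\leq\|f\|_{H_n}+\varepsilon$ for all $f\in\mathcal F$;
\item $H_n\rightarrow H_{n+1}$ is injective on the ball of radius $\rho$;
\item $\dim C_{n+1}\geq c$.
\end{enumerate}
\end{proposition}
\begin{proof}
Replacing $f$ by $\left(\begin{smallmatrix}0&f\\f^{\ast}&0\end{smallmatrix}\right)$, we may assume that each $f$ is self-adjoint. Let $r$ bound the lengths of the words occurring in $\mathcal F$. Let $M\geq1$ bound the sum of the norms of the coefficients of each $f$. Take $R$ from Lemma \ref{local} for $r$ and $\varepsilon/(2M)$.

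For a closed path $q$ in $X_n$, the functional $\hol(q)$ depends on finitely many coordinates. Up to translation, there are finitely many closed paths of length at most $4R+2r$. Choose $R''$ so that, for each of them, these coordinates lie within $R''$ of the path. Put $R_{n+1}=R+r+R''$. None of these constants depends on $Z$, which we now take sufficiently large. In particular, (S1) holds.

\textit{Choice of the coloring.} Let $\bar f$ be the image of $f$ over $\C\Gamma_n$. By \eqref{fibres} with $\omega=0$, we have $\|\bar f\|_{\Gamma_n}\leq\|f\|_{H_n}$. Fix a coloring for which the conclusion of Lemma \ref{colors} holds for all $\bar f$, with radius $R$ and error $\varepsilon/2$.

\textit{Choice of the code.} Let $Q$ be the compact group of $n$-admissible patterns on $\Gamma_{n+1}$. By Corollary \ref{exist}(1), it restricts onto $(\F_2^S)^Z$. Put $b=\lfloor|Z|^{1/4}\rfloor$. Let $\widehat C_{n+1}$ be spanned by one element of $Q$ extending the marker and by $b-1$ independent Haar-random elements of $Q$.

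Since $|Z|\geq98^{g/2-1}$, each set $\widehat U_{n+1}\cap N_{g/10}(p)$ has $O(100^{g/10})=O(|Z|^{0.21})$ vertices. Now $b-1$ uniform vectors fail to span an $\F_2$-space of dimension $d$ with probability at most $2^{d-b+1}$. A union bound over $p$ shows that (S2) holds with probability tending to one.

Every linear combination which involves a random generator is uniformly distributed on $Z$. Its vertices in $Z$ are independently good, each with probability less than $1/1000$. Outside an event of probability exponentially small in $|Z|$, it is non-zero on $Z$ and has at most $|Z|/100$ good vertices there. A union bound over the $2^b$ combinations gives (S3) and $\dim C_{n+1}=b$. Fix such a code. Then (3) holds.

\textit{The operators on a new copy.} For the moment, let $\kappa=\kappa_{n+1}$ be any linear map. Let $\omega\in P_{n+1}$ have codeword $u$ at $Z$. For $x\in N_R(Z)$, choose a geodesic from $x$ to $\pi(x)=\pi_Z(x)$.

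A word of length at most $r$, read from $x$ and ending at $y\in N_R(Z)$, traces a path. Close up this path by the two chosen geodesics and the geodesic in $Z$ between $\pi(y)$ and $\pi(x)$. The resulting closed path has length at most $4R+2r$, so it lifts to $X_n$. By the choice of $R_{n+1}$, the product of $a_\omega$ along it depends only on $u$, and not on $\kappa$. The lamp values read by the word also depend only on $u$.

Change the gauge so that the signs on $Z$ are $\sigma=(-1)^{\kappa(u)}$ and the product of the signs along each chosen geodesic is $1$. Group the vertices of $N_R(Z)$ into blocks according to $\pi$. The compression of $\varrho_\omega(f)$ to $N_R(Z)$ then takes the form
$$(T^{f,u})_\sigma,$$
where the block matrix $T^{f,u}$ depends only on $f$ and $u$. It is defined for every $u\in C_{n+1}$, and it vanishes at distances greater than $2R+r$. The sizes and norms of its blocks are bounded independently of $Z$.

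Let $R'$ be given by Lemma \ref{signs} for these bounds and $\varepsilon/2$. Extend $u$ to an element of $Q$ and pull it back to $\omega'\in P_n$. An $R'$-ball of $Z$ is a tree. Together with the blocks over it and their $r$-neighborhoods, it lifts to $X_n$. The same change of gauge identifies the compression of $T^{f,u}$ to this ball with a compression of $\varrho_{\omega'}(f)$. So its norm is at most $\|f\|_{H_n}$.

\textit{Choice of the signs.} Choose the linear map $\kappa$ uniformly at random. For each $u\neq0$, the vector $\kappa(u)$ is uniform. There are at most $2^{|Z|^{1/4}}$ codewords. By Lemma \ref{signs}, we can therefore fix $\kappa$ so that
\begin{equation}\label{oncopy}
\big\|(T^{f,u})_{(-1)^{\kappa(u)}}\big\|\leq\|f\|_{H_n}+\varepsilon/2
\end{equation}
for all $f\in\mathcal F$ and $u\neq0$. We obtain (S4) at the same time by applying the lemma to the adjacency matrix, whose compressions to trees have norm at most $20$. For $u=0$, all the lamps and signs above are trivial, and \eqref{oncopy} holds by the choice of the coloring.

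\textit{Proof of \textup{(1)} and \textup{(2)}.} Let $\omega\in P_{n+1}$ and $T=\varrho_\omega(f)$. Each word acts as a weighted permutation, so the functions of Lemma \ref{local} satisfy
$$\Big\|T-\sum_i\varphi_iT\varphi_i\Big\|\leq\varepsilon/2.$$
The norm of $\sum_i\varphi_iT\varphi_i$ is at most the supremum of the norms of the compressions of $T$ to the supports of the $\varphi_i$. For a ball of radius $R$, lifting to $X_n$ bounds this norm by $\|f\|_{H_n}$. For the neighborhood of a new copy, translate and use \eqref{oncopy}. Now \eqref{fibres} gives (1).

An element of $H_n$ of length at most $2\rho$ which dies in $H_{n+1}$ lies in $V_n$, because short closed paths lift. There are finitely many elements of $V_n$ of this length, and each depends on finitely many coordinates. By Corollary \ref{exist}(2), the non-zero ones remain non-zero in $V_{n+1}$ when $Z$ is large. This proves (2).
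\end{proof}

\section{Product groups}\label{Sec-Prod}

In this section, we choose an infinite system whose limit group satisfies the conjecture. We then find the projection for its square.

\subsection{The conjecture for the limit group}

\begin{proposition}\label{limit}
There is an infinite system such that $H=\varinjlim H_n$ satisfies the Baum-Connes conjecture, the maps $H_n\rightarrow H$ are injective on balls of radius tending to infinity, and $\dim C_{n+1}\geq\dim C_n+n$ for $n\geq1$.
\end{proposition}
\begin{proof}
A \textit{bound} is a pair $(f,t)$, where $f$ is a square matrix over $\Q(i)E$ and $t$ is a positive rational number. It \textit{holds} in a quotient group $G$ of $E$ if $\|f\|_G<t$. Let $A$ be a quotient of $C^{\ast}_{\max}(E)$, and let $\mathcal I$ be a finite set of bounds. Write $A/\mathcal I$ for the largest quotient of $A$ in which $\|f\|\leq t$ for all $(f,t)\in\mathcal I$.

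If the map onto $C^{\ast}_r(G)$ factors through $A$, then
\begin{equation}\label{colim}
C^{\ast}_r(G)=\varinjlim A/\mathcal I,
\end{equation}
where $\mathcal I$ runs over the finite sets of bounds holding in $G$. Indeed, an element of the kernel is within $t$ of some $f\in\Q(i)E$ with $\|f\|_G<t$, for arbitrarily small $t$. Recall that $K$-theory commutes with inductive limits.

Enumerate the matrices over $\Q(i)E$ as $f_1,f_2,\dots$. Also enumerate the countably many pairs $(\mathcal I_k,y_k)$, where $\mathcal I_k$ is a finite set of bounds and $y_k\in K_{\ast}(C^{\ast}_{\max}(E)/\mathcal I_k)$. We start with the empty system. Along the way we record finitely many bounds at each stage, all of which hold in the current group.

Suppose that $H_n$ has been constructed. Consider each $k\leq n$ for which $\mathcal I_k$ holds in $H_n$. Since $\mu_{H_n}$ is surjective, some $x_{k,n}\in\Ktop(H_n)$ assembles to the image of $y_k$. By \eqref{colim}, there is a finite set $\mathcal I_{k,n}\supseteq\mathcal I_k$ of bounds holding in $H_n$ such that
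\begin{equation}\label{witness}
y_k\ \text{ and }\ \mu^{\max}_{H_n}(x_{k,n})\ \text{ have the same image in }\ K_{\ast}(C^{\ast}_{\max}(H_n)/\mathcal I_{k,n}).
\end{equation}
Record the bounds in $\mathcal I_{k,n}$.

Next, choose $\rho_n\geq n$, larger than all the earlier radii, such that every quotient $G$ of $H_n$ into which the $\rho_n$-ball injects satisfies
$$\|f_k\|_G\geq\|f_k\|_{H_n}-2^{-n}\qquad(k\leq n).$$
This is possible because norms are approximated on finitely supported vectors. By Proposition \ref{step}, we can choose $H_{n+1}$ so that all recorded bounds still hold, the $\rho_n$-ball injects, and the code has the required dimension.

The $\rho_n$-ball of $H_n$ then injects into $H$. Lifting finitely supported vectors gives $\|f\|_H\leq\liminf\|f\|_{H_n}$. Together with the choice of $\rho_n$, this shows that
\begin{equation}\label{strong}
\|f_k\|_H=\lim_{n\rightarrow\infty}\|f_k\|_{H_n}\qquad\text{for all }k.
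\end{equation}
In particular, $\|f\|_H\leq t$ for every recorded bound $(f,t)$.

We now prove surjectivity. By \eqref{colim}, any class in $K_{\ast}(C^{\ast}_r(H))$ is the image of some $y_k$ such that $\mathcal I_k$ holds in $H$. By \eqref{strong}, $\mathcal I_k$ holds in $H_n$ for some $n\geq k$. The map $C^{\ast}_{\max}(H_n)\rightarrow C^{\ast}_r(H)$ factors through $C^{\ast}_{\max}(H_n)/\mathcal I_{k,n}$. By \eqref{witness} and naturality, our class is $\mu_H$ of the image of $x_{k,n}$.

For injectivity, suppose that $\mu_H(x)=0$. By Lemma \ref{lift}, $x$ comes from some $x_n\in\Ktop(H_n)$. By \eqref{colim}, the class $\mu^{\max}_{H_n}(x_n)$ vanishes in $K_{\ast}(C^{\ast}_{\max}(H_n)/\mathcal I)$ for some finite set $\mathcal I$ of bounds holding in $H$. By \eqref{strong}, these bounds hold in $H_m$ for some $m\geq n$. Thus the image $x_m\in\Ktop(H_m)$ of $x_n$ satisfies $\mu_{H_m}(x_m)=0$. Since $\mu_{H_m}$ is injective, $x_m=0$, and hence $x=0$.
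\end{proof}

\subsection{A spectral gap for the product}
In $\Q H_n$, consider the commuting projections $e_s=(1-t_s)/2$. Put $N=\sum_{s\in S}e_s$, and let $P$ be the spectral projection of $N$ for $\{99,100\}$. It is a polynomial in the lamps. Define the self-adjoint element
$$\Delta=\big(100(1-P)+PN\big)\otimes1-\sum_{s\in S}(Pe_s\,s\,e_{s^{-1}}P)\otimes s$$
of $\Q[H_n\times H_n]$. The formula does not depend on $n$.

\begin{proposition}\label{gap}
The spectrum of $\Delta$ in $C^{\ast}_r(H_n\times H_n)$ lies in $\{0\}\cup[50,200]$. The spectral projection for $0$ has trace $\sum_{j=1}^n|C_j|^{-2}$.
\end{proposition}
\begin{proof}
As in \eqref{fibres}, it suffices to study $(\varrho_\omega\otimes\varrho_{\omega'})(\Delta)$ for $\omega,\omega'\in P_n$. This operator preserves $\ell^2$ of each set $\{(x,hx):x\in\Gamma_n\}$, for $h\in\Gamma_n$. Identify this set with $X_n$.

Call an edge $\{x,xs\}$ \textit{active} if both ends are good for $\omega$, $s\in\omega(x)$ and $s^{-1}\in\omega(xs)$. Each vertex lies on at most $100$ active edges. Our operator is a diagonal matrix with entries $99$ or $100$, minus the adjacency matrix of the active edges with signs
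$$a_\omega(x,xs)\,a_{\omega'}(hx,hxs).$$
In particular, its norm is at most $200$.

Call a copy $B$ of type $j$ \textit{marked} if the codeword of $\omega$ at $B$ is $m_j$. A marked copy is a connected component of the active graph, so distinct marked copies are disjoint. Let $u'$ be the codeword of $\omega'$ at $hB$. Up to a change of gauge, the operator on $B$ is the Laplacian of $Z_j$ with signs $(-1)^{\kappa_j(m_j+u')}$. There are two cases.
\begin{itemize}
\item If $u'\neq m_j$, it is at least $99-21=78$ by (S4).
\item If $u'=m_j$, the signs cancel. The kernel is spanned by a vector of constant modulus, and the other eigenvalues are at least $78$.
\end{itemize}

Outside the marked copies, split the active edges according to Lemma \ref{structure}(2). Those in the spanning tree form a forest of degree at most $100$, so their signed adjacency matrix has norm at most $20$. The others form vertex-disjoint subgraphs of unmarked copies.

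By (S3), each of these subgraphs occupies at most a fraction $1/100$ of its copy. By Lemma \ref{graphs}(1), its adjacency matrix has norm at most $20+100\cdot\frac1{100}=21$. Signs cannot increase this norm. Hence the operator is at least $99-20-21=58$ outside the marked copies. This proves the first assertion.

For the trace, we need the diagonal entry of the kernel projection at $(e,e)$. It equals $1/|Z_j|$ if $e$ lies in a copy of type $j$ at which both $\omega$ and $\omega'$ have codeword $m_j$. Otherwise it is zero. There are $|Z_j|$ copies of type $j$ through $e$. By Corollary \ref{exist}(3), the event has probability $|C_j|^{-2}$ for each of them. The events for different copies are disjoint, so integration gives the stated sum.
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Let $H$ be the group of Proposition \ref{limit}. It is finitely generated, and $\mu_H$ is an isomorphism.

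Since larger and larger balls of $H_n$ inject into $H$, each moment $\tau(\Delta^k)$ in $H_n\times H_n$ eventually equals the corresponding moment in $H\times H$. The spectral measures therefore converge weakly. By Proposition \ref{gap}, the limit measure is supported in $\{0\}\cup[50,200]$. The trace is faithful, so this set contains the spectrum of $\Delta$ in $C^{\ast}_r(H\times H)$.

The spectral projection $p$ for $0$ thus belongs to $C^{\ast}_r(H\times H)$, and
$$\tau(p)=\sum_{j=1}^{\infty}4^{-\dim C_j}.$$
The base $4$ expansion of this number has infinitely many non-zero digits, with gaps tending to infinity. Hence $\tau(p)$ is irrational. By Lemma \ref{known}(2), no non-zero multiple of $[p]$ lies in the image of $\mu_{H\times H}$.
\end{proof}

\section{Applications}\label{Sec-App}

In this section, we prove the two assertions of Corollary \ref{cor-intro}. We keep the group $H$ and the projection $p$ from the last proof.

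\subsection{The K\"unneth formula}
A $C^{\ast}$-algebra $A$ \textit{satisfies the K\"unneth formula} if, for every $C^{\ast}$-algebra $B$, the external product fits into an exact sequence
$$0\rightarrow K_{\ast}(A)\otimes K_{\ast}(B)\rightarrow K_{\ast}(A\otimes_{\min}B)\rightarrow\mathrm{Tor}(K_{\ast}(A),K_{\ast}(B))\rightarrow0.$$

\begin{proposition}
For $A=B=C^{\ast}_r(H)$, the class $[p]$ has infinite order in the cokernel of the external product. Hence $C^{\ast}_r(H)$ does not satisfy the K\"unneth formula.
\end{proposition}
\begin{proof}
Since $\mu_H$ is surjective, Lemma \ref{known}(2) shows that $\tau$ is rational on $K_0(A)$. It is therefore rational on products of two even classes. A product of two odd classes is the image of a Bott class under a homomorphism from $C(\mathbb T^2)$ to a matrix algebra over $A\otimes_{\min}A$. Every trace on $C(\mathbb T^2)$ vanishes on the Bott class.

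Thus $\tau$ is rational on the degree zero part of the image, and no non-zero multiple of $[p]$ lies in it. The last assertion follows because the Tor group is a torsion group.
\end{proof}

\subsection{The equivariant coarse Baum-Connes conjecture}
Let a group $G$ act properly and isometrically on a proper metric space $X$. The equivariant coarse conjecture asserts that the assembly map from $\varinjlim_kK^G_{\ast}(P_k(X))$ to the $K$-theory of the equivariant Roe algebra is an isomorphism. For a finitely generated group acting on itself with a word metric, this map is identified with $\mu_G$ (cf. \cite{Roe}). Theorem \ref{main} therefore gives the following.

\begin{proposition}
Let $X$ be the group $H$ with a word metric. Then $X$ has bounded geometry, and the equivariant coarse Baum-Connes conjecture holds for the action of $H$ on $X$. It fails for the product action of $H\times H$ on $X\times X$.
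\end{proposition}

\begin{remark}\label{rem-open}
Our argument does not decide whether the non-equivariant coarse Baum-Connes conjecture is closed under products. Proposition \ref{step} controls finitely many matrices and a small family of patterns at each stage. The Roe algebra allows arbitrary coefficient functions of unbounded rank, and our estimates do not cover these. We also note that $H$ has torsion and is not finitely presented.
\end{remark}

\end{document}
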